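\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\title[Pentagon and modular forms]{The pentagon equation and\\ modular Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\GT}{\widehat{GT}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
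\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{abstract}
We extend the $\ell$-adic Galois representation of every newform of weight at least two to the profinite Grothendieck-Teichm\"uller group $\GT$. For forms without complex multiplication, the Galois image has finite index in the image of $\GT$, and the index is one for almost all $\ell$. As a consequence, $\GT$ acts on an infinite non-solvable extension of $\Q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We compare two groups on the cohomology of modular curves (Theorem \ref{thm:main}):
\begin{itemize}
\item The absolute Galois group $G_\Q$, which acts there through the representations attached to modular forms (\cite{De1}).
\item The profinite Grothendieck-Teichm\"uller group $\GT$ (\cite{Dr}), which is defined by the pentagon and hexagon equations and contains $G_\Q$.
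\end{itemize}
Whether the two groups coincide is a question of Ihara (\cite{I1}). We show that the non-CM part of the cuspidal cohomology distinguishes them at most by a finite index.

Let $\hat F_2$ be the free profinite group on $x$ and $y$. An element of $\GT$ is a pair $\sigma=(\lambda,\varphi)\in\hat\Z^\times\times[\hat F_2,\hat F_2]$ such that $x\mapsto x^\lambda$, $y\mapsto\varphi^{-1}y^\lambda\varphi$ is an automorphism of $\hat F_2$ and the following hold:
\begin{itemize}
\item the hexagon equations: $\varphi(x,y)\varphi(y,x)=1$ and
$$\varphi(z,x)z^\mu\varphi(y,z)y^\mu\varphi(x,y)x^\mu=1\qquad (xyz=1,\ \lambda=2\mu+1);$$
\item the pentagon equation, in the profinite pure braid group on four strings:
\begin{multline*}
\varphi(x_{12},x_{23}x_{24})\varphi(x_{13}x_{23},x_{34})\\
=\varphi(x_{23},x_{34})\varphi(x_{12}x_{13},x_{24}x_{34})\varphi(x_{12},x_{23}).
\end{multline*}
\end{itemize}
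The homomorphism $\lambda:\GT\to\hat\Z^\times$ restricts to the cyclotomic character of $G_\Q$. Through $\lambda$ we regard every Dirichlet character, and the $\ell$-adic cyclotomic character $\chi$, as characters of $\GT$.

Fix a prime $\ell$ and an embedding $\overline\Q\subset\Ql$. By a \emph{newform} we mean a normalized cuspidal newform $f=\sum a_nq^n$ of weight $k\geqslant2$, of any level and any nebentypus $\varepsilon_f$. Let $\rho_f:G_\Q\to\GL_2(\Ql)$ be its representation, with $\tr\,\rho_f(\mathrm{Frob}_p)=a_p$ for almost all $p$. We write $f\otimes\psi$ for the newform associated with the twist of $f$ by a Dirichlet character $\psi$.

\begin{thm}\label{thm:main}
With every newform $f$ one can associate a continuous representation $\tilde\rho_f:\GT\to\GL_2(\Ql)$ so that the following hold.
\begin{enumerate}
\item[(i)] The restriction of $\tilde\rho_f$ to $G_\Q$ is $\rho_f$, and $\det\tilde\rho_f=\varepsilon_f\chi^{k-1}$.
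\item[(ii)] We have $\tilde\rho_{f\otimes\psi}\simeq\tilde\rho_f\otimes\psi$ for every Dirichlet character $\psi$, and $\tilde\rho_{f^\alpha}\simeq\alpha(\tilde\rho_f)$ for every $\alpha\in\Gal(\Ql/\Q_\ell)$.
\item[(iii)] Let $f_1,\dots,f_r$ be newforms without complex multiplication. Under $\tilde\rho_{f_1}\oplus\dots\oplus\tilde\rho_{f_r}$, the images of $G_\Q$ and $\GT$ have the same Zariski closure, and the former has finite index in the latter.
\item[(iv)] Let $f$ be a newform without complex multiplication. Then $\tilde\rho_f(\GT)=\rho_f(G_\Q)$ for all but finitely many $\ell$.
\end{enumerate}
\end{thm}

In particular, every Galois invariant tensor built from non-CM newforms is $\GT$-invariant.

Serre's modularity conjecture, proved in \cite{KW,Ki}, gives a consequence in which modular forms do not appear. Let $\mathcal S$ be the set of odd continuous representations $\bar\rho:G_\Q\to\GL_2(\F_q)$, in all characteristics $\ell\geqslant5$, whose image contains $\SL_2(\F_q)$ and whose Serre weight is less than $\ell$. Let $L$ be the compositum of $\Q^{\mathrm{ab}}$ and the fields cut out by the projectivizations of all $\bar\rho\in\mathcal S$. A cyclotomic twist does not change such a field and can be chosen to make the weight at most $\ell+1$ (\cite{Ed}). So the weight condition excludes only two values.

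\begin{cor}\label{cor:main}
\begin{enumerate}
\item[(i)] Every odd irreducible continuous representation $G_\Q\to\GL_2(\overline\F_\ell)$ extends to $\GT$.
\item[(ii)] The surjection $G_\Q\to\Gal(L/\Q)$ extends to a continuous homomorphism $\GT\to\Gal(L/\Q)$.
\end{enumerate}
\end{cor}

The corresponding problem for mixed Tate motives has recently been settled. Furusho \cite{F} identified the pentagon equation with the confluence relations of Hirose and Sato. The Deligne-Drinfeld conjecture was proved in \cite{O} (see also \cite{W}), and Hirose \cite{H} gave a second proof based on \cite{F}. Together with \cite{Br,HM}, it implies that $G_\Q$ and $\GT$ have the same Zariski closure on the $\ell$-adic unipotent fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$. Only iterated extensions of powers of $\chi$ occur there. Theorem \ref{thm:main} is a counterpart for $\GL_2$.

On the profinite side, $\GT$ has been studied in genus one in \cite{NS,En2,MN} and in higher genus in \cite{Bo,LNS}. It is formal that $\GT$ acts on the cohomology of modular curves. To split off a single newform one needs to know that this action commutes with the Hecke operators, and I have not found this in the literature. Our proof lifts an automorphism to a covering and then fills in punctures. That idea is due to others: see \cite{I2,En1} for Kummer coverings and \cite{T} for Belyi maps. The shape of the action in Lemma \ref{lem:shape} is modelled on Nakamura's formula for the Tate curve (\cite{N}).

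We do not decide whether $G_\Q=\GT$, and we do not obtain the pentagon-free presentation of $\GT$ suggested in \cite{F}. Parts (i) and (ii) of Theorem \ref{thm:main} include CM forms, but we prove (iii) and (iv) only without CM.

The argument has three steps. The pentagon equation makes the Hecke correspondences equivariant (Theorem \ref{thm:1}). This yields the representations $\tilde\rho_f$ (Theorem \ref{thm:2}). Their compatibility with twists then bounds their images (\S\ref{sec:images}).

\section{The action on the modular group}\label{sec:recall}
This section collects known facts on braid groups in the form we need.

Let $b_1,b_2,b_3$ be the standard generators of the braid group $B_4$, and put $y_2=b_1^2$ and $y_3=b_2b_1^2b_2$. By \cite{Dr,IM}, the group $\GT$ acts continuously on $\hat B_4$ by
\begin{equation}\label{eq:action}
\sigma(b_1)=b_1^\lambda,\qquad
\sigma(b_i)=\varphi(y_i,b_i^2)^{-1}\,b_i^\lambda\,\varphi(y_i,b_i^2)\quad(i=2,3).
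\end{equation}
This is the place where the pentagon equation is used. The action preserves $\hat B_3$, the closure of $\langle b_1,b_2\rangle$.

Let $F$ be the kernel of the retraction $B_4\to B_3$ sending $b_3\mapsto b_1$. It is freely generated by
$$u=b_3b_1^{-1}\qquad\text{and}\qquad v=b_2u^{-1}b_2^{-1}$$
(\cite{GL}), and $\hat B_4=\hat F\rtimes\hat B_3$. Conjugation by $b_1$ and $b_2$ is given by
\begin{equation}\label{eq:twists}
b_1:\ u\mapsto u,\ v\mapsto vu,\qquad\qquad b_2:\ u\mapsto v^{-1},\ v\mapsto vuv.
\end{equation}
Both automorphisms fix $z=uvu^{-1}v^{-1}$. We denote the first one by $\tau$.

By Nielsen's theorem, $\Out(F)=\GL_2(\Z)$ via the basis $u,v$ of $F^{\mathrm{ab}}$. The image of $B_3$ is $\Gamma:=\SL_2(\Z)$, and $b_1$ goes to $T=\mat1101$. We use the following congruence subgroup property, where $\hat\Gamma$ is the full profinite completion.

\begin{thm}[\cite{A}]\label{thm:Asada}
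The homomorphism $\hat\Gamma\to\Out(\hat F)$ is injective.
\end{thm}

We write $\Inn(h)$ for $g\mapsto hgh^{-1}$.

\begin{lem}\label{lem:h}
Let $\sigma\in\GT$. Put $h=\varphi(y_3,b_3^2)$ and $\sigma^\circ=\Inn(h)\circ\sigma$. Then $h\in\hat F$, $\tau(h)=h$, $\sigma^\circ(b_1)=b_1^\lambda$ and $\sigma^\circ(u)=u^\lambda$. In particular $\sigma(\hat F)=\hat F$.
\end{lem}

\begin{proof}
The element $b_1$ commutes with $y_3$ and $b_3$, hence with $h$. The image of $h$ in $\hat B_3$ is $\varphi(y_3,b_1^2)$, which is trivial because $\varphi\in[\hat F_2,\hat F_2]$. By \eqref{eq:action} we have $\sigma^\circ(b_i)=b_i^\lambda$ for $i=1,3$, so $\sigma^\circ(u)=u^\lambda$. Finally, $\hat F$ is the closed normal subgroup generated by $u$.
\end{proof}

Thus $\GT$ preserves the kernel of $\hat B_3\to\Out(\hat F)$. By Theorem \ref{thm:Asada} it acts on $\hat\Gamma$, and $\sigma(T)=T^\lambda$. We put
$$\Pi=\hat\Gamma\rtimes\GT,\qquad K=\GL_2(\hat\Z).$$
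The natural homomorphism
\begin{equation}\label{eq:inj}
\Pi\longrightarrow\Out(\hat F)\times\GT
\end{equation}
is injective, again by Theorem \ref{thm:Asada}. Let $m:\Pi\to K$ be the action on $\hat F^{\mathrm{ab}}$.

\begin{lem}\label{lem:Galois}
There is an isomorphism over $G_\Q$ between $\hat\Gamma\rtimes G_\Q\subset\Pi$ and the fundamental group of the moduli stack $\mathcal M_{1,1}$ of elliptic curves over $\Q$, under which $m$ is the Tate module of the universal curve.
\end{lem}

\begin{proof}
Let $\mathcal U$ be the variety of monic separable cubics $P$ over $\Q$. By \cite{IM} we have $\pi_1(\mathcal U)=\hat B_3\rtimes G_\Q$ with the action \eqref{eq:action}, at a tangential base point where the first two roots collide. The family $Y^2=P(X)$ gives a morphism $\mathcal U\to\mathcal M_{1,1}$. In a suitable basis its topological monodromy is our map $B_3\to\Gamma$. Hence it induces an isomorphism $\hat\Gamma\rtimes G_\Q\simeq\pi_1(\mathcal M_{1,1})$.

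Let $m'$ be the Tate module. It agrees with $m$ on $\hat\Gamma$. For $\sigma\in G_\Q$ the matrix $m(\sigma)^{-1}m'(\sigma)$ therefore centralizes $\SL_2(\hat\Z)$, so it is a scalar $\epsilon(\sigma)$. At the base point the curve is a quadratic twist of a Tate curve, and its vanishing cycle spans the line $\hat\Z u$ fixed by $T$. So $m'(\sigma)u=\pm\lambda u$, while $m(\sigma)u=\lambda u$. Hence $\epsilon$ is a character with values in $\{\pm1\}$. The element $-1\in\Gamma$ is central in $\pi_1(\mathcal M_{1,1})$. Composing our isomorphism with the automorphism $\gamma\sigma\mapsto\epsilon(\sigma)\gamma\sigma$ gives the claim.
\end{proof}

\section{The pentagon equation implies the Hecke equivariance}
In this section we lift the Hecke correspondences from $\Gamma$ to $\Pi$.

Fix $n\geqslant1$ and put $\delta=\mat n001$. Let $K_0$ (resp. $K^0$) be the subgroup of $K$ of matrices whose lower left (resp. upper right) entry is divisible by $n$. Then $\delta K_0\delta^{-1}=K^0$. Put
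$$\Gamma_0=\Gamma\cap K_0,\quad\Gamma^0=\Gamma\cap K^0,\quad\Pi_0=m^{-1}(K_0),\quad\Pi^0=m^{-1}(K^0).$$
The isomorphism $j:\Gamma_0\to\Gamma^0$, $\gamma\mapsto\delta\gamma\delta^{-1}$, extends to an isomorphism $\hat\jmath$ between the closures $\hat\Gamma_0$ and $\hat\Gamma^0$ in $\hat\Gamma$.

\begin{thm}\label{thm:1}
The groups $\Pi_0$ and $\Pi^0$ surject onto $\GT$. The map $\hat\jmath$ extends to an isomorphism $J:\Pi_0\to\Pi^0$ which commutes with the projections to $\GT$ and satisfies
$$m(J(\pi))=\delta\,m(\pi)\,\delta^{-1}\qquad(\pi\in\Pi_0).$$
\end{thm}

\subsection{The fixed group of a Dehn twist}
We first determine the shape of the action of $\GT$ on $\hat F$. Put $u_i=v^iuv^{-i}$, and let $\hat P$ be the closed subgroup generated by $u_0$ and $u_1$.

\begin{lem}\label{lem:fixed}
The fixed group of $\tau$ in $\hat F$ is $\hat P$.
\end{lem}

\begin{proof}
By \eqref{eq:twists}, $\tau$ fixes $u_0$ and $u_1$. Conversely, let $g\in\hat F$ be fixed by $\tau$. Let $Q$ be a finite quotient of $\hat F$, and let $e$ be the order of $u$ in $Q$. The Fox derivatives $\partial_u,\partial_v:\hat F\to R:=\F_2[Q]$ are the continuous crossed homomorphisms dual to $u,v$. They satisfy
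\begin{equation}\label{eq:Fox}
g-1=\partial_ug\cdot(u-1)+\partial_vg\cdot(v-1).
\end{equation}
The automorphism $\tau^e$ sends $v$ to $vu^e$ and induces the identity of $Q$. So the chain rule gives
$$\partial_u(\tau^eg)=\partial_ug+\partial_vg\cdot v\,(1+u+\dots+u^{e-1}).$$
Since $\tau^eg=g$, the element $\partial_vg\cdot v$ is killed by $1+u+\dots+u^{e-1}$. It therefore equals $w(u-1)$ for some $w\in R$, and
$$\partial_vg\cdot(v-1)=w(u_0-1)-wv^{-1}(u_1-1).$$
By \eqref{eq:Fox} we get $g-1\in R(u_0-1)+R(u_1-1)$. Thus $g$ fixes the trivial coset in $Q/\langle u_0,u_1\rangle$. As $Q$ is arbitrary, $g\in\hat P$.
\end{proof}

\begin{lem}\label{lem:shape}
In the notation of Lemma \ref{lem:h}, we have $h\in\hat P$ and $\sigma^\circ(v)=pv$ with $p\in\hat P$. Write $p=p(u_0,u_1)$ as a profinite word and define $s=s(\sigma)\in\hat\Z$ by $p(x,x)=x^s$. Then $m(\sigma)=\mat\lambda s01$.
\end{lem}

\begin{proof}
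The assertion on $h$ follows from Lemmas \ref{lem:h} and \ref{lem:fixed}. From $\sigma^\circ(b_1)=b_1^\lambda$ we get $\sigma^\circ\tau=\tau^\lambda\sigma^\circ$ on $\hat F$. Evaluating at $v$ gives $\tau^\lambda(\sigma^\circ(v))=\sigma^\circ(v)u^\lambda$. Since $\tau^\lambda(v)=vu^\lambda$, the element $p=\sigma^\circ(v)v^{-1}$ is fixed by $\tau^\lambda$. It is fixed by $\tau$ because $\lambda$ is a unit, and Lemma \ref{lem:fixed} applies. The formula for $m(\sigma)$ follows by abelianization.
\end{proof}

\subsection{Isogenies}
We describe a cyclic isogeny of degree $n$ in terms of the group $F$.

Let $F'$ be the kernel of the map $F\to\Z/n$ sending $u\mapsto0$ and $v\mapsto1$. It is freely generated by $u_0,\dots,u_{n-1}$ and $v^n$. Define a surjection $\kappa:F'\to F$ by
$$\kappa(u_0)=u_0,\qquad\kappa(u_i)=u_1\ \ (1\leqslant i\leqslant n-1),\qquad\kappa(v^n)=v.$$
Then also $\kappa(u_n)=u_1$. The kernel of $\kappa$ is normally generated in $F'$ by the elements $v^izv^{-i}=u_iu_{i+1}^{-1}$ with $1\leqslant i\leqslant n-1$. Equivalently,
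\begin{equation}\label{eq:kernel}
\ker\kappa=\langle gzg^{-1}\mid g\in F\setminus F'\rangle.
\end{equation}
Geometrically, $F'$ is the fundamental group of a torus with $n$ punctures, and $\kappa$ fills in all of them but one. We extend $\kappa$ to the completions. It restricts to the identity on $\hat P$.

We call $\theta\in\Aut(\hat F)$ \emph{admissible} if $\theta(\hat F')=\hat F'$ and there is $\theta'\in\Aut(\hat F)$ with $\kappa\theta=\theta'\kappa$. The admissible automorphisms form a closed subgroup, on which $\theta\mapsto\theta'$ is a continuous homomorphism.

\begin{lem}\label{lem:geometric}
Let $\theta\in\hat B_3$ lie over $\gamma\in\hat\Gamma_0$. Then $\theta$ is admissible, and the class of $\theta'$ in $\Out(\hat F)$ is $\hat\jmath(\gamma)$.
\end{lem}

\begin{proof}
By continuity we may assume that $\theta\in B_3$ and $\gamma\in\Gamma_0$. The group $F'$ is the inverse image of the lattice $\Z u+\Z nv\subset F^{\mathrm{ab}}$, which $\gamma$ preserves. So $\theta(F')=F'$. Since $\theta(z)=z$, the kernel \eqref{eq:kernel} is preserved too, and $\theta$ induces an automorphism $\theta'$ of $F$. On abelianizations, $\kappa$ is the map $F'\to\Z u+\Z nv$ followed by $u\mapsto u$, $nv\mapsto v$. Hence $\theta'$ acts on $F^{\mathrm{ab}}$ by $\delta\gamma\delta^{-1}$. We conclude by Nielsen's theorem.
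\end{proof}

The following computation is the key step.

\begin{prop}\label{prop:key}
Every $\sigma\in\GT$ is admissible, and $\sigma'=\tau^{(n-1)s(\sigma)}\circ\sigma$.
\end{prop}

\begin{proof}
We treat $\sigma^\circ$ first. It preserves $\hat F'$ because $m(\sigma)\in K_0$. Put $p_i=v^ipv^{-i}=p(u_i,u_{i+1})$, so that $\sigma^\circ(v^i)=p_0\cdots p_{i-1}v^i$. We have
\begin{equation}\label{eq:pi}
\kappa(p_0)=p,\qquad\kappa(p_i)=p(u_1,u_1)=u_1^s\quad(1\leqslant i\leqslant n-1).
\end{equation}
Put $t=(n-1)s$. For $1\leqslant i\leqslant n-1$ we compute
\begin{align*}
\kappa\sigma^\circ(u_0)&=u_0^\lambda=\sigma^\circ(u_0)=\tau^t\sigma^\circ\kappa(u_0),\\
\kappa\sigma^\circ(u_i)&=p\,u_1^\lambda\,p^{-1}=\sigma^\circ(u_1)=\tau^t\sigma^\circ\kappa(u_i),\\
\kappa\sigma^\circ(v^n)&=p\,u_1^t\,v=p\,v\,u^t=\tau^t\sigma^\circ\kappa(v^n).
\end{align*}
Here
\begin{itemize}
\item The first equality of the second line comes from \eqref{eq:pi} and
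$$\sigma^\circ(u_i)=(p_0\cdots p_{i-1})\,u_i^\lambda\,(p_0\cdots p_{i-1})^{-1}.$$
\item The first equality of the third line comes from \eqref{eq:pi} and the formula for $\sigma^\circ(v^n)$.
\item The last equality of each line uses that $\tau$ fixes $\hat P$ pointwise, and in the third line also $\tau^t(v)=vu^t$.
\end{itemize}
Therefore $\kappa\sigma^\circ=\tau^t\sigma^\circ\kappa$. Now $\sigma=\Inn(h^{-1})\sigma^\circ$ with $h\in\hat P\subset\hat F'$, and $\kappa(h)=h=\tau(h)$. This gives $\kappa\sigma=\tau^t\sigma\kappa$.
\end{proof}

We can now prove Theorem \ref{thm:1}. By Lemma \ref{lem:shape} we have $\Pi_0=\hat\Gamma_0\rtimes\GT$. For $\gamma\in\hat\Gamma_0$ and $\sigma\in\GT$, put
$$J(\gamma\sigma)=\hat\jmath(\gamma)\,T^{(n-1)s(\sigma)}\,\sigma\in\Pi.$$
Let $\theta\in\hat B_3$ be a lift of $\gamma$. By Lemma \ref{lem:geometric} and Proposition \ref{prop:key}, the map \eqref{eq:inj} sends $J(\gamma\sigma)$ to the pair formed by the class of $(\theta\sigma)'$ and $\sigma$. This pair depends multiplicatively on $\theta\sigma$. Since \eqref{eq:inj} is injective, $J$ is a homomorphism.

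The identity $m\circ J=\delta m\delta^{-1}$ holds on $\hat\Gamma_0$ by continuity. It holds on $\GT$ because
$$T^{(n-1)s}\mat\lambda s01=\mat\lambda{ns}01=\delta\mat\lambda s01\delta^{-1}.$$
So $J$ maps $\Pi_0$ into $\Pi^0$. It induces the identity on $\GT$ and the isomorphism $\hat\jmath$ on the kernels of the projections. Hence it is an isomorphism. \qed

\section{The Hecke equivariance gives the representations}
In this section we construct $\tilde\rho_f$ and prove (i) and (ii) of Theorem \ref{thm:main}.

Fix $k\geqslant2$, and let $W$ be the dual of the representation $\Sym^{k-2}\Q_\ell^2$ of $\GL_2(\Q_\ell)$. For an open subgroup $K'\subset K$, let $\CC(K')$ be the space of locally constant functions $K'\to W$. The group $K'$ acts on it by $(g\phi)(x)=g\phi(g^{-1}x)$. Put
$$\HH=H^1(\Gamma,\CC(K)),\qquad\HH_\pa=\ker\bigl(\HH\to H^1(\langle T\rangle,\CC(K))\bigr).$$

The space $\CC(K)$ is a union of finite dimensional continuous $\Pi$-modules, with $\Pi$ acting through $m$. For such modules, $H^1$ of $\Gamma$ agrees with continuous $H^1$ of $\hat\Gamma$. Hence $\GT=\Pi/\hat\Gamma$ acts on $\HH$, continuously at each finite level. It preserves $\HH_\pa$ because $\sigma(T)=T^\lambda$.

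By Lemma \ref{lem:Galois}, the $G_\Q$-module $\HH$ is the direct limit over $N$ of the groups $H^1_{\text{\'et}}(Y(N)_{\overline\Q},\Sym^{k-2}R^1)$. Here $Y(N)$ is the modular curve of full level $N$, and $R^1$ is the first cohomology of the universal elliptic curve. Shapiro's lemma identifies $\HH$ with $H^1(\GL_2(\Q)^+,\CC(\GL_2(\Af)))$, where the coefficients are the $W$-valued functions that are right invariant under some open subgroup. Right translation gives the Hecke action of $\GL_2(\Af)$.

By the theorem of Eichler, Shimura and Deligne, together with multiplicity one (\cite{De1,De2}), we have
\begin{equation}\label{eq:ES}
\HH_\pa\otimes\Ql\simeq\bigoplus\nolimits_f\pi_f\otimes\rho_f^\vee
\end{equation}
as a module over $\GL_2(\Af)\times G_\Q$. The sum runs over the newforms of weight $k$, and the $\pi_f$ are irreducible, admissible and pairwise non-isomorphic. The $\rho_f$ are also irreducible (\cite{R1}) and pairwise non-isomorphic.

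\begin{thm}\label{thm:2}
The action of $\GT$ on $\HH$ commutes with that of $\GL_2(\Af)$. Consequently each $\rho_f$ has an extension $\tilde\rho_f$ to $\GT$ for which \eqref{eq:ES} is $\GT$-equivariant.
\end{thm}

\subsection{Commutation with the Hecke action}
We deduce Theorem \ref{thm:2} from Theorem \ref{thm:1}.

The right translations by $K$ commute with the left action of $\Pi$ on $\CC(K)$. The group $\GL_2(\Af)$ is generated by $K$ and the rational matrices $\delta=\mat n001$. So it suffices to treat one such $\delta$. Define
$$D:\CC(K_0)\to\CC(K^0),\qquad(D\phi)(x)=\delta\,\phi(\delta^{-1}x\delta).$$
Then $D(g\phi)=(\delta g\delta^{-1})D\phi$ for $g\in K_0$. Consider the isomorphisms
\begin{equation}\label{eq:chain}
\HH\xrightarrow{\ \mathrm{res}\ }H^1(\Gamma_0,\CC(K_0))\xrightarrow{\ (j,D)\ }H^1(\Gamma^0,\CC(K^0))\xleftarrow{\ \mathrm{res}\ }\HH.
\end{equation}
Here
\begin{itemize}
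\item The outer arrows restrict both cocycles and functions. They are bijective by Shapiro's lemma, since $K=\Gamma K_0=\Gamma K^0$. The left one is $\Pi_0$-equivariant, and the right one is $\Pi^0$-equivariant.
\item The middle arrow carries the action of $\pi\in\Pi_0$ to that of $J(\pi)$, because $J$ extends $\hat\jmath$ and $D(m(\pi)\phi)=m(J(\pi))D\phi$.
\end{itemize}
The elements $\pi$ and $J(\pi)$ have the same image in $\GT$, and every element of $\GT$ occurs. So the composite of \eqref{eq:chain} commutes with $\GT$.

This composite is the right translation by $\delta$. Indeed, let $c$ be a cocycle of $\GL_2(\Q)^+$ with values in $\CC(\GL_2(\Af))$. It is cohomologous to $c'(\gamma)=\delta\cdot c(\delta^{-1}\gamma\delta)$. For $\gamma\in\Gamma^0$ and $x\in K^0$ we have
$$c'(\gamma)(x\delta)=\delta\bigl(c(\delta^{-1}\gamma\delta)(\delta^{-1}x\delta)\bigr),$$
which is the transport of the restriction of $c$ along $(j,D)$.

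By Schur's lemma, $\mathrm{Hom}_{\GL_2(\Af)}(\pi_f,\HH_\pa\otimes\Ql)$ is a two dimensional representation of $\GT$ extending $\rho_f^\vee$. It occurs at a finite level, so it is continuous and defined over a finite extension of $\Q_\ell$. We define $\tilde\rho_f$ to be its dual. \qed

\subsection{Twists and determinants}
We shall use the following consequence of Theorem \ref{thm:2}:
\begin{equation}\label{eq:star}
\parbox{0.82\textwidth}{the $\rho_f^\vee$-isotypic component of the $G_\Q$-module $\HH_\pa\otimes\Ql$ is $\GT$-stable and is a sum of copies of $\tilde\rho_f^\vee$.}
\end{equation}

\begin{lem}\label{lem:twist}
Part (ii) of Theorem \ref{thm:main} holds.
\end{lem}

\begin{proof}
The function $\psi\circ\det$ on $K$ is $\Gamma$-invariant, and $\sigma\in\GT$ multiplies it by $\psi(\sigma)^{-1}$. Multiplication by this function is therefore a $\GT$-isomorphism
$$(\HH_\pa\otimes\Ql)\otimes\psi^{-1}\simeq\HH_\pa\otimes\Ql.$$
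Now compare the $\rho_{f\otimes\psi}^\vee$-isotypic components and apply \eqref{eq:star}.

Similarly, $\alpha$ acts semilinearly on $\HH_\pa\otimes\Ql$ and commutes with $\GT$. It carries the $\rho_f^\vee$-isotypic component to the $\rho_{f^\alpha}^\vee$-isotypic one, and \eqref{eq:star} applies again.
\end{proof}

\begin{lem}\label{lem:det}
We have $\det\tilde\rho_f=\varepsilon_f\chi^{k-1}$.
\end{lem}

\begin{proof}
Let $M\subset\CC(K)$ be the subspace of functions of level $N$. The self-duality of $W$, summed over $\GL_2(\Z/N)$, gives a perfect $\Pi$-equivariant pairing $M\times M\to\Q_\ell(\chi^{2-k})$. Let $\hat I$ be the closure of $\langle T\rangle$ in $\hat\Gamma$. The group $\GT$ acts on the pair $(\hat\Gamma,\hat I)$, so the cup product
$$H^1(\hat\Gamma,\hat I;M)\times H^1(\hat\Gamma,M)\longrightarrow H^2(\hat\Gamma,\hat I;\Q_\ell)\otimes\chi^{2-k}$$
is $\GT$-equivariant. The relative group $H^2(\hat\Gamma,\hat I;\Q_\ell)$ equals $H^1(\hat I,\Q_\ell)$, on which $\GT$ acts by $\chi^{-1}$. By Poincar\'e duality, the level $N$ part of $\HH_\pa$ thus carries a perfect $\GT$-equivariant pairing with values in $\chi^{1-k}$.

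On $G_\Q$ we have $\rho_f\otimes\chi^{1-k}\simeq\rho_f^\vee\otimes\varepsilon_f$. By \eqref{eq:star} and Lemma \ref{lem:twist}, the pairing gives
$$\tilde\rho_f\otimes\chi^{1-k}\simeq\tilde\rho_f^\vee\otimes\varepsilon_f.$$
Hence $\tilde\rho_f\simeq\tilde\rho_f\otimes\eta$ with $\eta=\varepsilon_f\chi^{k-1}/\det\tilde\rho_f$. The character $\eta$ is trivial on $G_\Q$, so the intertwining matrix commutes with the irreducible representation $\rho_f$. It is a scalar, and $\eta=1$.
\end{proof}

\section{Comparison of the images}\label{sec:images}
It remains to prove (iii) and (iv) of Theorem \ref{thm:main}, and Corollary \ref{cor:main}. Since $\lambda(G_\Q)=\hat\Z^\times$, we have
\begin{equation}\label{eq:product}
\GT=G_\Q\cdot\ker\lambda.
\end{equation}
In each case the point is to show that the image of $\ker\lambda$ lies in the Galois image.

\subsection{Zariski closures}
Let $f_1,\dots,f_r$ be as in (iii). After renumbering, we may assume that $f_1,\dots,f_d$ represent their classes modulo Dirichlet twists.

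\begin{lem}\label{lem:Goursat}
The image of $\Gal(\overline\Q/\Q^{\mathrm{ab}})$ under $\rho_{f_1}\oplus\dots\oplus\rho_{f_d}$ is Zariski dense in $\SL_2^d$.
\end{lem}

\begin{proof}
Let $G\subset\PGL_2^d$ be the Zariski closure of the projective image of $G_\Q$. Without complex multiplication, $\rho_{f_i}$ is irreducible on every open subgroup (\cite{R1}). So $G$ surjects onto each factor.

Suppose that $G$ does not surject onto the product of the $i$-th and $j$-th factors. By Goursat's lemma, $\rho_{f_i}\simeq\rho_{f_j}\otimes\eta$ for a continuous character $\eta$. The adjoint representations are then isomorphic, and their Hodge-Tate weights (\cite{Fa}) show that $f_i$ and $f_j$ have the same weight. Taking determinants, we see that $\eta$ has finite order. Hence $f_i=f_j\otimes\eta$, contrary to our choice.

So $G$ surjects onto every pair of factors. As $\PGL_2$ is simple and non-abelian, $G=\PGL_2^d$. The commutator subgroup of $G_\Q$ therefore has Zariski dense image in $\SL_2^d$.
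\end{proof}

By Lemmas \ref{lem:twist} and \ref{lem:det}, the group $\ker\lambda$ acts on $\tilde\rho_{f_1}\oplus\dots\oplus\tilde\rho_{f_r}$ through $\SL_2^d$. By Lemma \ref{lem:Goursat}, its subgroup $G_\Q\cap\ker\lambda$ is already dense there. In view of \eqref{eq:product}, the two Zariski closures agree.

For the index, let $V$ be the $\Q_\ell$-representation of $\GT$ obtained from $\bigoplus\tilde\rho_{f_i}$ by restriction of scalars from a finite extension of $\Q_\ell$. By Lemma \ref{lem:twist}, $V\otimes\Ql$ is again a sum of representations attached to non-CM newforms. So $G_\Q$ and $\GT$ have the same Zariski closure $G_V$ in $\GL(V)$. The $G_\Q$-module $V$ is Hodge-Tate at $\ell$. By Bogomolov's theorem \cite{Bg}, the image of $G_\Q$ is open in $G_V(\Q_\ell)$. Hence it has finite index in the compact image of $\GT$. This proves (iii).

\subsection{Almost all primes}
Let $f$ be a newform without complex multiplication, with coefficient field $E$. An \emph{inner twist} is an automorphism $\beta$ of $E$ such that $f^\beta=f\otimes\psi_\beta$ for a Dirichlet character $\psi_\beta$. Let $E_0$ be the fixed field of the group of inner twists, and let $H\subset G_\Q$ be the common kernel of the $\psi_\beta$. Let $E_{0,\ell}$ be the closure of $E_0$ in $\Ql$, and $\mathcal O$ its ring of integers. By \cite{R2}, Theorem 3.1, for all but finitely many $\ell$ we have, in a suitable basis,
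\begin{equation}\label{eq:Ribet}
\rho_f(H)=\{g\in\GL_2(\mathcal O)\mid\det g\in(\Z_\ell^\times)^{k-1}\}.
\end{equation}

Fix such an $\ell$, and let $\tilde H\subset\GT$ be the common kernel of the $\psi_\beta$. It contains $H$ and $\ker\lambda$. Any $\alpha\in\Gal(\Ql/E_{0,\ell})$ induces an inner twist $\beta$ on $E$. For $\sigma\in\tilde H$, Lemma \ref{lem:twist} gives
$$\alpha(\tr\,\tilde\rho_f(\sigma))=\tr\,\tilde\rho_{f^\beta}(\sigma)=\psi_\beta(\sigma)\,\tr\,\tilde\rho_f(\sigma)=\tr\,\tilde\rho_f(\sigma).$$
So all traces on $\tilde H$ lie in $E_{0,\ell}$. The matrices \eqref{eq:Ribet} span $M_2(E_{0,\ell})$, and the trace form is nondegenerate. It follows that $\tilde\rho_f(\tilde H)\subset\GL_2(E_{0,\ell})$.

This compact group stabilizes a lattice. It contains $\SL_2(\mathcal O)$, so the lattice is homothetic to $\mathcal O^2$, and $\tilde\rho_f(\tilde H)\subset\GL_2(\mathcal O)$. By Lemma \ref{lem:det} we obtain
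$$\tilde\rho_f(\ker\lambda)\subset\SL_2(\mathcal O)\subset\rho_f(G_\Q).$$
Together with \eqref{eq:product}, this proves (iv) and completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Representations modulo $\ell$}
By \cite{KW,Ki}, every odd irreducible $\bar\rho:G_\Q\to\GL_2(\overline\F_\ell)$ is the reduction of $\rho_f$ for a newform $f$. One may take its level prime to $\ell$ and its weight equal to the Serre weight of $\bar\rho$. The reduction of a $\GT$-stable lattice in $\tilde\rho_f$ proves Corollary \ref{cor:main} (i). For (ii) we must also control the field of definition.

\begin{prop}\label{prop:rational}
Every $\bar\rho:G_\Q\to\GL_2(\F_q)$ in $\mathcal S$ extends to a continuous homomorphism $\GT\to\GL_2(\F_q)$ whose determinant is trivial on $\ker\lambda$.
\end{prop}

\begin{proof}
Take $f$ as above, of level $N$ and weight $k<\ell$. Put $N'=N\prod_{p\mid6N}p^2$, which is prime to $\ell$. Removing from $f$ all coefficients $a_n$ with $(n,6N)\neq1$ gives a form $g$ on $\Gamma_1(N')$ that is an eigenform for all $T_n$. Let $\T$ be the $\Z_\ell$-algebra generated by the $T_n$ in weight $k$ and level $N'$. Let $\mm$ be the maximal ideal defined by the reduction $\bar g$ of $g$.

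We claim that $\T/\mm\subset\F_q$. For $n$ prime to $\ell$, the coefficient $a_n(\bar g)$ is zero or a polynomial in traces and determinants of $\bar\rho$. So it lies in $\F_q$. Hence, for $\alpha\in\Gal(\overline\F_\ell/\F_q)$, the cusp form $\bar g-\bar g^\alpha$ has nonzero coefficients only at multiples of $\ell$, and it is killed by the theta operator. A nonzero form with this property has filtration divisible by $\ell$ (\cite{Ka}). Since $k<\ell$, we get $\bar g=\bar g^\alpha$, which proves the claim.

We have $k<\ell$ and $\ell\nmid N'$, and $\bar\rho$ is irreducible. Under these conditions \cite{FJ}, Theorem 2.1, says that
$$\Lambda=H^1_\pa(\Gamma_1(N'),\Sym^{k-2}\Z_\ell^2)_\mm$$
is free of rank two over $\T_\mm$. By Shapiro's lemma, $\Lambda$ embeds in $\HH_\pa$ as the $\mm$-part of the cohomology of a $\Pi$-stable lattice of functions on $K$. The Hecke operators are given by double cosets in $\GL_2(\Af)$. By Theorem \ref{thm:2}, $\GT$ therefore acts $\T_\mm$-linearly on $\Lambda$, and we obtain $\GT\to\GL_2(\T_\mm)$.

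Specialize this representation at $g$. On $G_\Q$ the result is $\rho_f^\vee$, up to a twist by a power of $\varepsilon_f$ which depends on the normalization of the $T_n$. By \eqref{eq:star} and Lemma \ref{lem:twist}, it is the same twist of $\tilde\rho_f^\vee$ on $\GT$. The reduction of $\varepsilon_f$ takes values in $\F_q$. So reducing modulo $\mm$, untwisting and dualizing gives a homomorphism $\GT\to\GL_2(\F_q)$ with the characteristic polynomials of the reduction of $\tilde\rho_f$. Its restriction to $G_\Q$ is conjugate to $\bar\rho$ by the Brauer-Nesbitt theorem. Its determinant is trivial on $\ker\lambda$ by Lemma \ref{lem:det}.
\end{proof}

We now prove Corollary \ref{cor:main} (ii). For each of the fields $L_i$ cut out by the projectivization of a member of $\mathcal S$, choose one such member and an extension as in Proposition \ref{prop:rational}. Together with $\lambda$, they define a continuous homomorphism
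$$\Phi:\GT\longrightarrow\hat\Z^\times\times\prod\nolimits_i\PGL_2(\F_{q_i}),\qquad\Phi(G_\Q)=\Gal(L/\Q).$$
It sends $\ker\lambda$ into $\{1\}\times\prod_iS_i$, where $S_i=\PSL_2(\F_{q_i})$.

The group $G'=\Gal(\overline\Q/\Q^{\mathrm{ab}})$ surjects onto each non-abelian simple group $S_i$. Let $N_i$ be the kernel. The centralizer of $S_i$ in $\PGL_2(\F_{q_i})$ is trivial, so $\Gal(\overline\Q/L_i)$ is the kernel of the conjugation action of $G_\Q$ on $G'/N_i$. Hence distinct fields $L_i$ have distinct kernels $N_i$. By Goursat's lemma and compactness, $G'$ surjects onto $\prod_iS_i$.

Thus $\Phi(\ker\lambda)\subset\Phi(G_\Q)$. By \eqref{eq:product} we conclude that $\Phi(\GT)=\Gal(L/\Q)$. \qed

\end{document}
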